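\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{geometry}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{subclaim}[theorem]{Subclaim}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{remark}[theorem]{Remark}

\newcommand\R{\mathbb{R}}
\newcommand\Q{\mathbb{Q}}
\newcommand\PP{\mathbb{P}}
\newcommand\cc{\mathfrak{c}}
\newcommand\K{\mathcal{K}}
\newcommand\Pmax{\mathbb{P}_{\mathrm{max}}}
\newcommand\lh{\operatorname{lh}}
\newcommand\cat{{}^{\frown}}

\title{Determinacy Models in $MM(\cc)$:\\ A Proof of Woodin's Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
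We prove a conjecture of Woodin: if $MM(\cc)$ holds and $M$ is an inner model of $AD^+$ containing the reals with $\Theta^M=\omega_3$, then $M$ satisfies $AD_\R$. The proof uses no inner model theory. It rests on a counting theorem. Under $MM(\cc)$, if an inner model contains all the reals but no $\omega_1$-sequence of distinct reals, then every family of sets of reals which that model can wellorder has size at most $\cc$. The counting theorem also holds at larger cardinals. There it shows that Martin's Maximum cannot be obtained over a model of determinacy by $\Pmax$ followed by a set forcing which adds no $\omega_1$-sequences.
\end{abstract}

\section{Introduction}

Let $MM(\kappa)$ be Martin's Maximum for posets of cardinality at most $\kappa$. The fragment $MM(\cc)$ is tied to determinacy from both sides. Steel and Zoble \cite{SZ} showed that it implies $AD^{L(\R)}$, and Woodin \cite{Woo} forced it, without adding reals, over a model of $AD_\R$ + ``$\Theta$ is regular.'' Here $\Theta$ is the least nonzero ordinal onto which $\R$ cannot be mapped. Since $MM(\cc)$ implies $\cc=\omega_2$, it implies that $\Theta^M\leq\omega_3$ for every inner model $M$. The ground model of Woodin's extension attains this bound, and Woodin conjectured that only a model of $AD_\R$ can do so.

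\begin{conjecture}[{Woodin, \cite[Problem 8]{Woo}}]\label{conj}
Assume $MM(\cc)$. If $M$ is an inner model of $AD^+$ such that $\R\subseteq M$ and $\Theta^M=\omega_3$, then $M\models AD_\R$.
\end{conjecture}

The closest earlier result is due to Trang \cite{Tra}. He assumes $MM(\cc)$, an auxiliary hypothesis $(\dagger)$, and either $\neg\square(\omega_3)$ or the existence of a semi-saturated ideal on $\omega_2$. He concludes that such an $M$ either satisfies $AD_\R$ or fails to satisfy Strong Mouse Capturing. Levinson, Trang and Wilson \cite{LTW}, continuing \cite{LT}, study an analogue of Conjecture \ref{conj} for derived models under $PFA$. Their results under $PFA$ either exclude the Largest Suslin Axiom ($LSA$) or assume a form of mouse capturing.

This paper proves Conjecture \ref{conj} with no additional hypothesis (Theorem \ref{main}). The model $M$ in fact satisfies $AD_\R$ + ``$\Theta$ is regular,'' and by Woodin's forcing theorem this conclusion cannot be improved (Corollary \ref{exact}). The main step uses very little about $M$.

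\begin{theorem}\label{intro count}
Assume $MM(\cc)$. Let $M$ be an inner model of $ZF$ which contains all the reals but no $\omega_1$-sequence of distinct reals. If $\K\in M$ is a family of sets of reals which is wellorderable in $M$, then $|\K|\leq\cc$.
\end{theorem}

Section \ref{sec:reshape} introduces a version of the reshaping forcing of Jensen and Solovay \cite{JS}. Its main result, Theorem \ref{ssp}, says that this forcing preserves stationary sets whenever there are too many definable sets. In Section \ref{sec:count} we combine it with almost disjoint coding to prove a general form of Theorem \ref{intro count}, and in Section \ref{sec:ADR} we deduce the conjecture. Section \ref{sec:larger} applies the general form to the problem of forcing larger fragments of $MM$ over models of determinacy.

Throughout, $V$ satisfies $ZFC$, and cardinalities are computed in $V$. An inner model is a transitive model of $ZF$ which contains the ordinals and is definable from parameters. If $\R\subseteq M$, then $M$ contains every hereditarily countable set, and $\omega_1^M=\omega_1$. We write $OD^M(a,b)$ for the class of sets ordinal definable in $M$ from $a$ and $b$. This class has a canonical wellordering, which is definable in $M$ uniformly from $a$ and $b$.

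\section{Reshaping}\label{sec:reshape}

A set $A\subseteq\omega_1$ is reshaped if every $\beta<\omega_1$ is countable in $L[A\cap\beta]$. Jensen and Solovay \cite{JS} showed that such a set can be coded by a real. Schindler \cite{Sch03} used stationary set preserving reshaping to extract strength from Bounded Martin's Maximum; see also \cite{SS, Sch01}.

To see that a reshaping forcing preserves stationary sets, one builds a descending $\omega$-sequence of conditions which meets prescribed dense sets, in such a way that the inner model can recover a cofinal $\omega$-sequence from the limit. The arguments just cited do this using condensation in $L[A]$ or in a core model. We have no condensation, and our inner model will know nothing about the dense sets. Instead, each step of the construction begins by writing down an $\omega_1$-sequence which, together with a fixed set $B$, determines the length of the next condition. A counting argument provides one set $B$ which can always make this length large enough.

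All results in this section are theorems of $ZFC$.

\begin{definition}\label{covers}
Let $M$ be an inner model with $\R\subseteq M$, let $I\subseteq M$ be an infinite set,\footnote{We do not require $I\in M$. For Conjecture \ref{conj}, only the case $I=\R$ is needed.} and let $a\in M$.
\begin{enumerate}
\item $M$ \emph{covers} $I$ if every subset of $I$ of size at most $\omega_1$ is contained in the range of some function $f\in M$ with domain $\R$.
\item A set $B\subseteq I$ is \emph{locally $OD^M(a)$} if $B\cap u\in OD^M(a,u)$ for club many countable $u\subseteq I$.
\end{enumerate}
\end{definition}

Of course $M$ covers $\R$. If $M$ covers $I$, then every countable sequence from $I$ belongs to $M$, being the image of a countable sequence of reals under a function in $M$. It follows that every subset of $I$ in $OD^M(a)$ is locally $OD^M(a)$.

For the rest of this section, fix $M$, $I$ and $a$ as in Definition \ref{covers}, assume that $M$ covers $I$, and let
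\[\kappa=|I|^{\omega_1}.\]

\begin{definition}
A \emph{row} is a function $x:\omega_1\to I\times 2$. Let $X$ be the set of rows. Suppose $\alpha\leq\omega_1$ and $p:\alpha\to X$. We write $\lh(p)=\alpha$. For countable $\beta\leq\alpha$, define $p[\beta]:\beta\times\beta\to I\times 2$ by
\[p[\beta](k,j)=p(k)(j).\]
We say $p$ is \emph{reshaped} if for every countable limit ordinal $\beta$ with $0<\beta\leq\alpha$, some surjection of $\omega$ onto $\beta$ belongs to $OD^M(a,p[\beta])$.

Let $\Q$ be the set of reshaped sequences of countable length, with $q\leq p$ if $q$ extends $p$.
\end{definition}

The rows need not be in $M$, but each $p[\beta]$ is in $M$, because $M$ covers $I$. Since $|X|=\kappa=\kappa^\omega$, we have $|\Q|=\kappa$. Initial segments of conditions are conditions.

\begin{lemma}\label{basic}\leavevmode
\begin{enumerate}
\item\label{one row} If $p\in\Q$ and $x\in X$, then $p\cat x\in\Q$.
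\item\label{lengthen} If $p\in\Q$ and $\lh(p)\leq\gamma<\omega_1$, then $p$ has an extension in $\Q$ of length exactly $\gamma$.
\item\label{limit} Suppose $\alpha$ is a countable limit ordinal, $q:\alpha\to X$, and every proper initial segment of $q$ is in $\Q$. If some sequence $\langle k_n:n<\omega\rangle$ cofinal in $\alpha$ belongs to $OD^M(a,q[\alpha])$, then $q\in\Q$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (\ref{one row}) holds because adding one row introduces no new limit ordinal.

For (\ref{lengthen}), let $\alpha=\lh(p)$. Pick $w\in 2^\omega$ coding a wellordering of $\omega$ of type $\gamma+\omega$, and pick a row $x$ such that the second coordinate of $x(n)$ is $w(n)$ for all $n<\omega$. Extend $p$ to $q$ by setting $q(k)=x$ for $\alpha\leq k<\gamma$. If $\beta$ is a limit ordinal with $\alpha<\beta\leq\gamma$, then $w$ is definable from $q[\beta]$ and $\alpha$, and a surjection of $\omega$ onto $\beta$ is definable from $w$ and $\beta$. So $q\in\Q$.

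For (\ref{limit}), note that if $0<\beta<\alpha$, then some surjection of $\omega$ onto $\beta$ belongs to $OD^M(a,q[\alpha])$. For limit $\beta$ this is because $q[\beta]$ is a restriction of $q[\alpha]$, and the other cases follow by adding finitely many points. Let $f_n$ be the least surjection of $\omega$ onto $k_n+1$ in the canonical wellordering of $OD^M(a,q[\alpha])$. Then $(n,m)\mapsto f_n(m)$ maps $\omega\times\omega$ onto $\alpha$ and belongs to $OD^M(a,q[\alpha])$.
\end{proof}

We now let each subset of $I$ read an ordinal from a row. Write $\chi_B$ for the characteristic function of $B$.

\begin{definition}
Let $B\subseteq I$ and let $x=\langle (y_j,\epsilon_j):j<\omega_1\rangle$ be a row. Let $g_B(x)$ be the least $j$ such that $\chi_B(y_j)=\epsilon_j$, if there is one. Given $h:X\to\omega_1$, we say $B$ \emph{escapes} $h$ if there is a row $x$ such that $g_B(x)$ is defined and $g_B(x)>h(x)$.
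\end{definition}

\begin{lemma}\label{escape}
For any $h:X\to\omega_1$, at most $|I|^\omega$ subsets of $I$ fail to escape $h$.\footnote{The argument is a relative of the proof of de Groot's theorem \cite{dG} that a hereditarily Lindel\"of Hausdorff space has size at most $\cc$.}
\end{lemma}
\begin{proof}
Let $\mathcal B$ be the family of subsets of $I$ which do not escape $h$, and suppose $|\mathcal B|>|I|^\omega$. There are only $|I|^\omega$ pairs $(u,t)$ such that $t\subseteq u\subseteq I$ and $u$ is countable. Thus at most $|I|^\omega$ members of $\mathcal B$ are determined, among the members of $\mathcal B$, by their intersection with some countable set. So we may fix $B^*\in\mathcal B$ such that for every countable $u\subseteq I$ there is $B\in\mathcal B\setminus\{B^*\}$ with $B\cap u=B^*\cap u$.

By recursion on $j<\omega_1$, choose $B_j\in\mathcal B\setminus\{B^*\}$ which agrees with $B^*$ on $\{y_i:i<j\}$, and then choose $y_j\in B_j\triangle B^*$. Let $x$ be the row given by
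\[x(j)=(y_j,\,1-\chi_{B^*}(y_j)).\]
Since $B_j$ agrees with $B^*$ at $y_i$ for $i<j$ and disagrees with it at $y_j$, we have $g_{B_j}(x)=j$ for every $j<\omega_1$. Taking $j>h(x)$, we see that $B_j$ escapes $h$. This is a contradiction.
\end{proof}

\begin{theorem}\label{ssp}
Suppose more than $\kappa$ subsets of $I$ are locally $OD^M(a)$. Then $\Q$ adds no countable sequences of ordinals and preserves stationary subsets of $\omega_1$.
\end{theorem}
\begin{proof}
Both conclusions follow from one claim.

\begin{claim}\label{master}
Let $p_0\in\Q$, let $S\subseteq\omega_1$ be stationary, and let $\langle D_i:i<\omega_1\rangle$ be dense open subsets of $\Q$. Then there are a nonzero limit ordinal $\alpha\in S$ and a condition $q\leq p_0$ of length $\alpha$ such that for every $i<\alpha$, some proper initial segment of $q$ is in $D_i$.
\end{claim}
\begin{proof}
For $y\in I$, let $c_y$ be the constant row with value $(y,0)$. Let $T=\Q\times\omega_1\times I$, so that $|T|=\kappa$. For each $t=(p,i,y)\in T$ and each $x\in X$, use Lemma \ref{basic} to choose a condition
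\[r(t,x)\leq p\cat x\cat c_y\]
which lies in $D_i$ and has length greater than $i$. Define $h_t:X\to\omega_1$ by $h_t(x)=\lh(r(t,x))$.

By Lemma \ref{escape}, at most $\kappa\cdot|I|^\omega=\kappa$ subsets of $I$ fail to escape one of the functions $h_t$. So we can fix a set $B\subseteq I$ which is locally $OD^M(a)$ and escapes every $h_t$. For each $t\in T$, choose a row $x_t$ such that $g_B(x_t)>h_t(x_t)$. By Lemma \ref{basic}(\ref{lengthen}), there is a condition $e(t)\leq r(t,x_t)$ of length exactly $g_B(x_t)$. If $t=(p,i,y)$ and $k=\lh(p)$, then $e(t)$ has the following properties.
\begin{enumerate}[(a)]
\item $e(t)\leq p$, $e(t)\in D_i$, and $\lh(e(t))>\max(i,k+1)$.
\item $e(t)(k+1)=c_y$.
\item $\lh(e(t))=g_B(e(t)(k))$.
\end{enumerate}

Let $C$ be a club of countable subsets of $I$ witnessing that $B$ is locally $OD^M(a)$. Let $\mu$ be a large regular cardinal. Since $S$ is stationary, there is a countable $Y\prec H_\mu$ such that $I,\Q,p_0,e,C\in Y$ and $\alpha=Y\cap\omega_1\in S$. Let $u=Y\cap I$. Then $u\in C$, because $C\in Y$.

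Enumerate $\alpha\times u$ as $\langle(i_n,y_n):n<\omega\rangle$. Starting from $p_0$, define
\[p_{n+1}=e(p_n,i_n,y_n),\qquad k_n=\lh(p_n).\]
By induction each $p_n$ is in $Y$, so $k_n<\alpha$. By (a), the sequence $\langle k_n:n<\omega\rangle$ is strictly increasing and cofinal in $\alpha$. Let $q=\bigcup_n p_n$. Then $q$ has length $\alpha$, its proper initial segments are conditions, and $q{\upharpoonright}k_{n+1}\in D_{i_n}$ for each $n$. It remains to show that $q\in\Q$.

\begin{subclaim}\label{trace}
$u$ and $B\cap u$ belong to $OD^M(a,q[\alpha])$.
\end{subclaim}
\begin{proof}
We check that $u$ is the set of first coordinates of values of $q[\alpha]$. Suppose $k,j<\alpha$, and take $n$ such that $k<k_n$. Since $p_n,k,j\in Y$, we have $q(k)(j)=p_n(k)(j)\in Y$, so the first coordinate of $q(k)(j)$ is in $u$. Conversely, (b) gives $q[\alpha](k_n+1,0)=(y_n,0)$ for each $n$. Thus $u$ is definable from $q[\alpha]$. As $u\in C$, we have $B\cap u\in OD^M(a,u)\subseteq OD^M(a,q[\alpha])$.
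\end{proof}

\begin{subclaim}\label{decode}
$\langle k_n:n<\omega\rangle\in OD^M(a,q[\alpha])$.
\end{subclaim}
\begin{proof}
By (c), $k_{n+1}=g_B(q(k_n))$. We know that $k_{n+1}<\alpha$, and that all the first coordinates of values of $q[\alpha]$ lie in $u$. So $k_{n+1}$ is the least $j<\alpha$ such that
\[q[\alpha](k_n,j)\in\big((B\cap u)\times\{1\}\big)\cup\big((u\setminus B)\times\{0\}\big).\]
This recursion uses only the ordinal $k_0$ and the sets $q[\alpha]$, $u$ and $B\cap u$, and it can be carried out in $M$. Now apply Subclaim \ref{trace}.
\end{proof}

By Subclaim \ref{decode} and Lemma \ref{basic}(\ref{limit}), $q\in\Q$.
\end{proof}

Claim \ref{master} implies that the intersection of countably many dense open subsets of $\Q$ is dense. So $\Q$ adds no countable sequences of ordinals, and in particular it preserves $\omega_1$.

Now suppose $S\subseteq\omega_1$ is stationary and $p_0$ forces that $\dot E$ is a club in $\omega_1$. Let $D_i$ be the set of $p\in\Q$ such that either $p$ is incompatible with $p_0$, or $p\Vdash\check\jmath\in\dot E$ for some $j$ with $i\leq j<\lh(p)$. Each $D_i$ is open, and is dense by Lemma \ref{basic}(\ref{lengthen}). Let $\alpha\in S$ and $q\leq p_0$ be given by Claim \ref{master}. All initial segments of $q$ are compatible with $p_0$. So $q$ forces that $\dot E\cap\alpha$ is unbounded in $\alpha$, and hence that $\alpha\in\dot E\cap S$.
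\end{proof}

\section{Counting definable sets}\label{sec:count}

The next lemma adapts the coding argument of \cite{JS} to our notion of reshaping. We use the following consequence of $MA_{\omega_1}$, from \cite{MS}. If $\mathcal A$ is a family of $\omega_1$ pairwise almost disjoint infinite subsets of $\omega$ and $\mathcal A'\subseteq\mathcal A$, then there is $z\subseteq\omega$ such that $\mathcal A'=\{A\in\mathcal A:z\cap A\text{ is infinite}\}$.

\begin{lemma}\label{coding}
Assume $MA_{\omega_1}$, and let $M$, $I$, $a$ and $X$ be as in Section \ref{sec:reshape}. If there is a reshaped $P:\omega_1\to X$, then $M$ contains an $\omega_1$-sequence of distinct reals.
\end{lemma}
\begin{proof}
Let $\Lambda$ be the set of nonzero countable limit ordinals. Since $M$ covers $I$, there is $f\in M$ with domain $\R$ whose range contains the first coordinate of $P(k)(j)$ for all $k,j<\omega_1$. Let $\hat f(v,\epsilon)=(f(v),\epsilon)$. Working in $V$, choose $s:\omega_1\times\omega_1\to\R\times2$ such that $\hat f(s(k,j))=P(k)(j)$. For $\beta\in\Lambda$, let $s_\beta=s{\upharpoonright}(\beta\times\beta)$. Each $s_\beta$ is hereditarily countable, and $\hat f\circ s_\beta=P[\beta]$.

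Define a partial function $F\in M$ as follows. Given $\beta\in\Lambda$ and $t:\beta\times\beta\to\R\times2$, let $F(t)$ be the least real, in the canonical wellordering of $OD^M(a,\hat f\circ t)$, which codes a wellordering of $\omega$ of type $\beta$. Since $P$ is reshaped,
\[r_\beta=F(s_\beta)\]
is defined for every $\beta\in\Lambda$. The reals $r_\beta$ are distinct, because they code different ordinals.

Fix in $M$ a family $\langle A_{r,n}:r\in\R,\ n<\omega\rangle$ of pairwise almost disjoint infinite subsets of $\omega$. For $\beta\in\Lambda$, choose $w_\beta\subseteq\omega$ coding $s_{\beta+\omega}$, in the usual coding of hereditarily countable sets by reals. By $MA_{\omega_1}$, there is $z\subseteq\omega$ such that for all $\beta\in\Lambda$ and $n<\omega$,
\[n\in w_\beta\iff z\cap A_{r_\beta,n}\text{ is infinite}.\]
Both $z$ and $s_\omega$ belong to $M$. In $M$, define $\langle t_\beta:\beta\in\Lambda\rangle$ by the following recursion.\footnote{Formally, set $t_\beta=\emptyset$ whenever the instruction is undefined. The induction shows that this never happens.}
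\begin{enumerate}
\item $t_\omega=s_\omega$.
\item For $\beta\in\Lambda$, $t_{\beta+\omega}$ is the set coded by $\{n<\omega:z\cap A_{F(t_\beta),n}\text{ is infinite}\}$.
\item If $\beta$ is a limit point of $\Lambda$, then $t_\beta=\bigcup\{t_\gamma:\gamma\in\Lambda\cap\beta\}$.
\end{enumerate}
By induction, $t_\beta=s_\beta$ for every $\beta\in\Lambda$. So $\langle r_\beta:\beta\in\Lambda\rangle=\langle F(t_\beta):\beta\in\Lambda\rangle$ belongs to $M$.
\end{proof}

\begin{theorem}\label{count}
Let $M$ be an inner model which contains all the reals but no $\omega_1$-sequence of distinct reals. Suppose $I\subseteq M$ is an infinite set which $M$ covers, $\kappa=|I|^{\omega_1}$, and $MM(\kappa)$ holds. Then for each $a\in M$, at most $\kappa$ subsets of $I$ are locally $OD^M(a)$. In particular, any family of subsets of $I$ which belongs to $M$ and is wellorderable in $M$ has size at most $\kappa$.
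\end{theorem}
\begin{proof}
Suppose the first assertion fails for some $a$. By Theorem \ref{ssp}, the associated poset $\Q$, which has size $\kappa$, preserves stationary subsets of $\omega_1$. For each $\gamma<\omega_1$, the conditions of length at least $\gamma$ are dense by Lemma \ref{basic}(\ref{lengthen}). So $MM(\kappa)$ gives a filter containing conditions of arbitrarily large countable length. Its union is a reshaped $P:\omega_1\to X$. Also $MM(\kappa)$ implies $MA_{\omega_1}$, since $MA_{\omega_1}$ is equivalent to its restriction to c.c.c.\ posets of size at most $\omega_1$. Now Lemma \ref{coding} contradicts our assumption on $M$.

For the second assertion, let $a\in M$ be a wellordering of the family. Every member of the family is in $OD^M(a)$, and so is locally $OD^M(a)$.
\end{proof}

Recall that $MM(\cc)$ implies $\cc=2^{\omega_1}=\omega_2$.\footnote{$MA_{\omega_1}$ gives $\cc=2^{\omega_1}\geq\omega_2$. The proof that $2^{\omega_1}=\omega_2$ in \cite{FMS} applies $MM$ only to posets of countable sequences from $\omega_2$, and these have size at most $\omega_2^\omega=\cc$.} So if $I=\R$, then $\kappa=\cc$, and Theorem \ref{count} yields Theorem \ref{intro count}.

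Theorem \ref{count} also bounds families which need not belong to $M$. For $\K\subseteq P(\R)$, let $\overline{\K}$ be the set of $B\subseteq\R$ such that for every countable $u\subseteq\R$, there is $B'\in\K$ with $B\cap u=B'\cap u$. This closure operation is due to Martin, and it is the basis of the notion of the envelope of a pointclass (see \cite{Wil}).

\begin{corollary}
Assume $MM(\cc)$, and let $M$ and $\K$ be as in Theorem \ref{intro count}. Then $\overline{\K}$, as computed in $V$, has size at most $\cc$.
\end{corollary}
\begin{proof}
If $a\in M$ is a wellordering of $\K$, then every member of $\overline{\K}$ is locally $OD^M(a)$.
\end{proof}

\begin{corollary}
Assume $MM(\cc)$. If every set of reals which is ordinal definable from a real has the perfect set property, then there are only $\cc$ such sets.
\end{corollary}
\begin{proof}
Let $M$ be the class of sets hereditarily ordinal definable from reals. The range of an $\omega_1$-sequence of distinct reals in $M$ would be a counterexample to the hypothesis, since $\omega_1<\cc$. For each real $x$, the family of $OD(x)$ sets of reals belongs to $M$, together with its canonical wellordering. Apply Theorem \ref{intro count} to each of these $\cc$ families.
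\end{proof}

\section{$AD_\R$ from $MM(\cc)$}\label{sec:ADR}

We recall the Solovay sequence \cite{Sol}. Work for the moment in $ZF+AD+DC_\R$. For a set $a$, let $\theta(a)$ be the least nonzero ordinal onto which $\R$ cannot be mapped by a function ordinal definable from $a$. The Solovay sequence is the continuous increasing sequence $\langle\theta_\iota:\iota\leq\Omega\rangle$ such that
\begin{enumerate}
\item $\theta_0=\theta(\emptyset)$,
\item for $\iota<\Omega$, $\theta_{\iota+1}=\theta(A)$, where $A$ is any set of reals of Wadge rank $\theta_\iota$, and
\item $\theta_\Omega=\Theta$.
\end{enumerate}
We call $\Omega$ the length of the sequence. An inner model containing $\R$ inherits $DC_\R$ from $V$, so the definition makes sense in any such model of $AD$. The following result does not need $AD^+$.

\begin{theorem}\label{solovay}
Assume $MM(\cc)$, and let $M$ be an inner model of $AD$ with $\R\subseteq M$. Then $\theta(a)^M<\omega_3$ for every $a\in M$. Consequently, if $\Theta^M=\omega_3$, then the Solovay sequence of $M$ has length $\omega_3$.
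\end{theorem}
\begin{proof}
Since $M\models AD$, there is no $\omega_1$-sequence of distinct reals in $M$. Let $\K$ be the family of subsets of $\R\times\R$ in $OD^M(a)$. It is wellorderable in $M$, so $|\K|\leq\cc=\omega_2$ by Theorem \ref{intro count}. Whenever $0<\alpha<\theta(a)^M$, the family $\K$ contains a prewellordering of $\R$ of length $\alpha$. Thus $|\theta(a)^M|\leq\omega_2$, that is, $\theta(a)^M<\omega_3$.

Suppose $\Theta^M=\omega_3$. If $\Omega^M$ were $0$ or a successor, then $\Theta^M$ would have the form $\theta(a)^M$. So $\Omega^M$ is a nonzero limit ordinal, and $\langle\theta^M_\iota:\iota<\Omega^M\rangle$ is increasing and cofinal in $\omega_3$. Since $\omega_3$ is regular, $\Omega^M=\omega_3$.
\end{proof}

To pass from the Solovay sequence to $AD_\R$ we use two standard facts about $AD^+$. They are Theorems 9.10 and 9.24 of \cite{Woo}; see \cite[Section 2]{CLSSSZ} for these formulations.

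\begin{theorem}[Woodin]\label{adplus}
Assume $ZF+AD^+$.
\begin{enumerate}
\item Every inner model containing $\R$ satisfies $AD^+$.
\item If $V=L(P(\R))$ and the length of the Solovay sequence is a nonzero limit ordinal, then $AD_\R$ holds.
\end{enumerate}
\end{theorem}

We can now prove Conjecture \ref{conj}.

\begin{theorem}\label{main}
Assume $MM(\cc)$. If $M$ is an inner model of $AD^+$ such that $\R\subseteq M$ and $\Theta^M=\omega_3$, then $M$ satisfies $AD_\R$ + ``$\Theta$ is regular.''
\end{theorem}
\begin{proof}
Let $N=L(P(\R))^M$. Then $N$ is an inner model containing $\R$, and it satisfies $AD^+$ by Theorem \ref{adplus}(1). The models $M$ and $N$ have the same prewellorderings of $\R$, so $\Theta^N=\omega_3$. By Theorem \ref{solovay}, the Solovay sequence of $N$ has length $\omega_3$. By Theorem \ref{adplus}(2), $N\models AD_\R$.

Payoff sets and strategies for games on reals are coded by sets of reals, and $M$ and $N$ have the same sets of reals. So $M\models AD_\R$. Finally, $\Theta^M=\omega_3$ is regular in $V$, and hence in $M$.
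\end{proof}

In particular, under $MM(\cc)$ every inner model of $LSA$ which contains the reals has $\Theta<\omega_3$. The converse of Theorem \ref{main} is the result of Woodin mentioned in the introduction (see Theorem 9.39 and Section 9.2 of \cite{Woo}).

\begin{theorem}[Woodin]\label{pmax}
Suppose $N$ satisfies $ZF+V=L(P(\R))+AD^++AD_\R$ + ``$\Theta$ is regular,'' and $G$ is generic over $N$ for $\Pmax*Add(\omega_3,1)$. Then $N[G]$ satisfies $ZFC+MM(\cc)$, it has the same reals as $N$, and $\omega_3^{N[G]}=\Theta^N$.
\end{theorem}

\begin{corollary}\label{exact}
Let $N$ be a countable transitive model of $ZF+AD^++V=L(P(\R))$. The following are equivalent.
\begin{enumerate}
\item $N$ satisfies $AD_\R$ + ``$\Theta$ is regular.''
\item There is a transitive model $W\supseteq N$ of $ZFC+MM(\cc)$, with the same reals and ordinals as $N$, such that $\omega_3^W=\Theta^N$.
\end{enumerate}
Moreover, the theory $ZF+AD^++AD_\R$ + ``$\Theta$ is regular'' is equiconsistent with $ZFC+MM(\cc)$ + ``for some $\Gamma\subseteq P(\R)$, $L(\Gamma,\R)\models AD^+$ and $\Theta^{L(\Gamma,\R)}=\omega_3$.''
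\end{corollary}
\begin{proof}
Theorem \ref{pmax} shows that (1) implies (2). If (2) holds, then $N$ is definable in $W$ as $L(\Gamma,\R)$ for $\Gamma=P(\R)^N$, and Theorem \ref{main} applied in $W$ gives (1). The same two theorems give the equiconsistency.
\end{proof}

\begin{remark}
The familiar consequences of $MM(\cc)$ for $H_{\omega_2}$ do not suffice for Theorem \ref{main}. If $L(\R)\models AD$, then the $\Pmax$ extension of $L(\R)$ satisfies $MA_{\omega_1}$, $\cc=\omega_2$, saturation of the nonstationary ideal on $\omega_1$, and $\Theta^{L(\R)}=\omega_3$ (see \cite{Woo}). But $AD_\R$ fails in $L(\R)$.
\end{remark}

Our argument shows only that $\Q$ preserves stationary subsets of $\omega_1$, not that it is proper, and we do not know whether $PFA$ can replace $MM(\cc)$ in Theorem \ref{main}. Nor does Corollary \ref{exact} determine the consistency strength of $MM(\cc)$ alone.

\section{Larger fragments of $MM$}\label{sec:larger}

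It is natural to ask how much of $MM$ beyond $MM(\cc)$ can be forced over a model of determinacy. The case of posets of size $\cc^+$ is raised in \cite{CLSSSZ}. Theorem \ref{count} restricts both the ground model and the forcing. We begin with the analogue of Theorem \ref{solovay} one cardinal higher.

\begin{theorem}\label{next cardinal}
Assume $MM(\cc^+)$. Let $M$ be an inner model of $AD$ such that $\R\subseteq M$ and $\Theta^M=\omega_3$, and let $a\in M$. Then at most $\omega_3$ subsets of $\Theta^M$ are ordinal definable in $M$ from $a$ and a set of reals. If every subset of $\Theta^M$ in $M$ is definable in this way, then $(\Theta^+)^M<\omega_4$.
\end{theorem}
\begin{proof}
Let $I=\omega_3$. Any subset of $I$ of size $\omega_1$ is bounded below $\Theta^M$, so $M$ covers $I$. Since $2^{\omega_1}=\omega_2$, Hausdorff's formula gives $|I|^{\omega_1}=\omega_3=\cc^+$. By Theorem \ref{count}, for each $A\in P(\R)^M$, at most $\omega_3$ subsets of $I$ belong to $OD^M(a,A)$. The Wadge hierarchy of $M$ has length $\omega_3$ and each of its levels has size at most $\cc$, so there are only $\omega_3$ such sets $A$. This proves the first assertion. The second follows, because each ordinal below $(\Theta^+)^M$ is coded by a subset of $\Theta^M$ in $M$.
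\end{proof}

So if $M\models AD+V=L(P(\R))[E]$ for some set $E$, then no outer model of $M$ with the same reals can satisfy $MM(\cc^+)$ while having $\omega_3=\Theta^M$ and $\omega_4=(\Theta^+)^M$. Our last theorem makes no assumption on the form of the ground model.

\begin{theorem}\label{no set forcing}
Let $M$ be an inner model which contains all the reals but no $\omega_1$-sequence of distinct reals, and which covers every infinite set $I\subseteq M$. Suppose $V=M[G]$, where $G$ is generic over $M$ for an infinite poset $\PP\in M$. Then $MM(\kappa)$ fails for $\kappa=|\PP|^{\omega_1}$.
\end{theorem}
\begin{proof}
Let $I=\PP\times\kappa$, so that $|I|^{\omega_1}=\kappa$, and let $\mathcal X=P(I)^M$. If $Z\subseteq\kappa$ has the name $\dot Z$, then $\{(p,\xi)\in I:p\Vdash\check\xi\in\dot Z\}$ is a member of $\mathcal X$ which, together with $G$, determines $Z$. Thus $|\mathcal X|\geq2^\kappa>\kappa$.

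Since $V$ satisfies $AC$, there are an ordinal $\eta$ and a surjection $\varphi:\eta\to\mathcal X$ in $V$. Let $\dot\varphi\in M$ be a name for $\varphi$. For $p\in\PP$, let
\[\K_p=\{A\in\mathcal X:\exists\nu<\eta\ \ p\Vdash\dot\varphi(\check\nu)=\check A\}.\]
Each $\K_p$ belongs to $M$, and is wellordered in $M$ by assigning to $A$ the least such $\nu$. Moreover $\mathcal X=\bigcup_{p\in G}\K_p$. As $|G|\leq\kappa$, some $\K_p$ has size greater than $\kappa$. By Theorem \ref{count}, $MM(\kappa)$ fails.
\end{proof}

\begin{corollary}\label{pmax then closed}
Suppose $M$ is an inner model of $AD$ with $\R\subseteq M$, and $V=M[G_0][G_1]$, where
\begin{enumerate}
\item $G_0$ is generic over $M$ for a poset $\PP_0$ which is a surjective image of $\R$ in $M$ (for instance, $\Pmax$), and
\item $G_1$ is set generic over $M[G_0]$ and adds no $\omega_1$-sequences of elements of $M$.
\end{enumerate}
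Then $MM$ fails.
\end{corollary}
\begin{proof}
By Theorem \ref{no set forcing}, it suffices to show that $M$ covers every infinite $I\subseteq M$. Let $\varphi:\omega_1\to I$. By (2), $\varphi$ has a $\PP_0$-name $\dot\varphi\in M$. In $M$, consider the partial function on $\PP_0\times\omega_1$ which sends $(p,i)$ to $y$ when $p\Vdash\dot\varphi(\check\imath)=\check y$. Its range contains the range of $\varphi$, and $\PP_0\times\omega_1$ is a surjective image of $\R$ in $M$.
\end{proof}

\begin{remark}
The bound in Theorem \ref{no set forcing} is sharp. The poset of Theorem \ref{pmax} can be taken to have size $\omega_3$ in the extension, and it forces $MM(\omega_2)$. Corollary \ref{pmax then closed} does not apply to class forcing, such as the iteration used by Blue, Larson and Sargsyan \cite{BLS} to force the Axiom of Choice over a Nairian model.
\end{remark}

\end{document}
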